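# Negative-Weight Single-Source Shortest Paths in $O(m\log n\log(nW))$ Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a Las Vegas algorithm that solves single-source shortest paths (SSSP) with integer edge weights at least $-W$ in $O(m\log n\log(nW))$ time. The best previous bound is $O((m+n\log\log n)\log n\log\log n\log(nW))$ [Li, Mowry and Rao]. We also give a deterministic algorithm that runs in $O(m\log n\log(nW)(\log\log n)^4)$ time, nearly a logarithmic factor faster than the best previous deterministic algorithm [Duong].

The randomized algorithm avoids the $\log n\log\log n$ loss of directed low-diameter decompositions. Instead of diameters, it reduces the average range of a feasible price function that appears only in the analysis.

## 1 Introduction

In negative-weight SSSP we are given a directed graph with $n$ vertices, $m$ edges and integer weights at least $-W$, where $W\ge2$, together with a source $s$. We must output a shortest path tree from $s$ or a negative-weight cycle.

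Bellman-Ford takes $O(mn)$ time, and scaling brought this down to $O(m\sqrt n\log W)$ [Gol95]. Bernstein, Nanongkai and Wulff-Nilsen [BNW22] obtained the first near-linear bound by combining scaling with directed low-diameter decompositions (LDDs). Later work removed logarithmic factors [BCF23, LMR25] and then randomness [HJS25, Li25, Duo26]. For real weights, an $m^{1+o(1)}$ bound is now known [HLLZ26].

| Reference | Type | Running time, up to constants |
|---|---|---|
| [BNW22] | randomized | $m\log^8n\log W$ |
| [BCF23] | randomized | $(m+n\log\log n)\log^2n\log(nW)$ |
| [LMR25] | randomized | $(m+n\log\log n)\log n\log\log n\log(nW)$ |
| **Theorem 1.1** | randomized | $m\log n\log(nW)$ |
| [Li25] | deterministic | $(m+n\log\log n)\log^3n\log(nW)$ |
| [Duo26] | deterministic | $(m+n\log\log n)\log^2n\log(nW)$ |
| **Theorem 1.2** | deterministic | $m\log n\log(nW)(\log\log n)^4$ |

The factor $\log n\log\log n$ in [LMR25] is the best known loss of a directed LDD [BFHL25]. Improving that loss would improve Seymour's 1995 bound on the integrality gap of feedback arc set [Sey95]. Two questions arise.

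1. *Must shortest path algorithms pay the LDD loss?*
2. *Must deterministic algorithms pay an extra logarithmic factor?*

### 1.1 Our Results

The answer to both questions is no.

**Theorem 1.1.** There is a Las Vegas algorithm that returns a shortest path tree from $s$ or a negative-weight cycle in $O(m\log n\log(nW))$ time, with high probability and in expectation.

**Theorem 1.2.** There is a deterministic algorithm for the same task that runs in $O(m\log n\log(nW)(\log\log n)^4)$ time.

Theorem 1.1 improves on [LMR25] by a factor of $\log\log n$ at every density, and by $(\log\log n)^2$ on sparse graphs. It does not give a better LDD. We have made no attempt to keep the constants small.

### 1.2 Techniques

**Range instead of diameter.** As in [BCF23, FHL+25, LMR25], we recurse on sets that either are smaller or have shorter shortest paths. Earlier algorithms certify the second property by a diameter bound. It is enough that a fixed, unknown price function has small *range* on the set. Our key lemma says that two rounds of carving small in-balls and out-balls around random pivots shrink the average range by a constant factor, even if no diameter shrinks. We can therefore decrease radii geometrically, as Fakcharoenphol, Rao and Talwar [FRT04] do in undirected graphs.

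Random pivots go back to [CKR04], and our stages of growing budget follow [Sey95, BFHL25, LMR25]. The range guarantee holds only on average, so the sets that keep a large range might be exactly the expensive ones. We handle this by abandoning expensive sets at random, which is the "Russian roulette" device of Monte Carlo simulation.

**Solving shells separately.** Padding the boundary of a ball limits how often a path can cross it [HHWZ25, HJS25, Li25, Duo26]. We merge along an ordered cover as in [Duo26], but we keep the padding out of the main recursion and solve the shell around each boundary on its own. One thin shell per ball lets us use constant-time priority queues. A nested sequence of shells gives Theorem 1.2.

## 2 Preliminaries

We use the word RAM, with words that can hold a vertex name or an edge weight. Logarithms are base 2. We may assume that the graph is simple and that $s$ reaches every vertex, so $m\ge n-1$.

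For a *price function* $\phi$, let $w_\phi(u,v)=w(u,v)+\phi(u)-\phi(v)$. We call $\phi$ *feasible on $X$* if $w_\phi\ge0$ on all edges of $G[X]$.

**Definition 2.1 (restricted graph, after [BCF23]).** A graph $G=(V,E,w)$ is *restricted* if its weights are integers in $[-1,2n]$ and every cycle $Z$ has $w(Z)\ge|Z|$.

Except in Appendix B, $G$ is restricted. For $v\in X\subseteq V$, let $\delta_X(v)$ be the minimum weight of a path in $G[X]$ that ends at $v$; a single vertex counts as a path. Then $-|X|<\delta_X\le0$, and $\delta_X$ is feasible on $X$. To *solve* $X$ is to compute $\delta_X$.

**Volumes and lengths.** Let $\operatorname{vol}(v)$ be one plus the number of edges of $G$ incident to $v$, and extend $\operatorname{vol}$ additively to sets and to families of disjoint sets. The *length* $\ell(e)$ is $0$ if $w(e)\le0$, and otherwise is $w(e)$ rounded up to a power of two. Let $d_X$ denote $\ell$-distance in $G[X]$. All balls refer to $\ell$. Define
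$$\operatorname{pairs}(X,r)=\sum_{u,v\in X:\ d_X(u,v)\le r}\operatorname{vol}(u)\operatorname{vol}(v).$$
Let $\operatorname{heavy}(X,r,x)$ be the total volume of those $v\in X$ whose out-ball or in-ball of radius $r$ in $G[X]$ has volume more than $x$. By Markov's inequality,
$$\operatorname{heavy}(X,r,x)\le2\operatorname{pairs}(X,r)/x.\tag{1}$$

**Definition 2.2 (range).** Let $\pi(v)$ be the minimum of $w(P)-|P|$ over paths $P$ in $G$ that end at $v$. Let $\operatorname{rng}(X)=\max_X\pi-\min_X\pi$.

The algorithm never sees $\pi$. We have $\operatorname{rng}(V)\le2n$. Every edge satisfies $\pi(v)-\pi(u)\le w(u,v)-1$, and hence
$$\pi(v)-\pi(u)\le d_X(u,v)\qquad\text{for all }u,v\in X.\tag{2}$$

**Lemma 2.3.** If $P$ is a path in $G[X]$ with $w(P)\le0$, then $|P|\le\operatorname{rng}(X)$ and $\ell(P)\le2\operatorname{rng}(X)$. In particular, $\delta_X\equiv0$ if $\operatorname{rng}(X)<1$.

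*Proof.* Summing the edge inequality along $P$ gives $-\operatorname{rng}(X)\le w(P)-|P|\le-|P|$. The positive weights on $P$ sum to at most the number of its negative edges, so $\ell(P)\le2|P|$. ∎

**Definition 2.4 (peeling).** A *peeling* of $X$ starts with $U_1=X$. Step $i$ has a radius $R_i$ and a function $f_i:U_i\to\mathbb Z_{\ge0}\cup\{\infty\}$, and is of one of two kinds.

- In an *out-step*, $f_i(v)\le f_i(u)+\ell(u,v)$ for all edges $(u,v)$ of $G[U_i]$.
- In an *in-step*, $f_i(u)\le f_i(v)+\ell(u,v)$ for all such edges.

The step removes the *ball* $B_i=\{v\in U_i:f_i(v)\le R_i\}$ and leaves $U_{i+1}=U_i\setminus B_i$. The *parts* of the peeling are the balls and the final *remainder*. The *$\tau$-shell* of step $i$ is
$$S_i(\tau)=\{v\in U_i:R_i-\tau<f_i(v)\le R_i+\tau\}.$$

In all our peelings, $f_i$ is the distance from or to a pivot vertex.

**Definition 2.5 (random radii).** For an integer $J\ge1$, divide $[7r/8,r]$ into $2J$ intervals of length $\sigma=r/(16J)$. The distribution $\mathcal D(r,J)$ picks the $i$-th interval from the left with probability $2^{-i}$ for $i<2J$, and the last one otherwise. It then picks a uniform point in that interval. An *$(r,J)$-peeling* has at most $4^J$ steps, and draws each $R_i$ from $\mathcal D(r,J)$ independently of the earlier steps and of the choice of $f_i$ and its direction.

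Radii will only be compared with multiples of $2^{-O(\log n)}$, so each can be sampled in constant expected time.

**Black boxes.** We use three deterministic results.

- **(T1)** A set of $\log^{O(1)}n$ integers supports insertion, deletion and finding the minimum in $O(1)$ time [PT14].
- **(T2)** A priority queue on $n^{O(1)}$ integers supports each operation in $O(\log\log n)$ time [Tho04].
- **(T3)** Negative-weight SSSP takes $O((m+n\log\log n)\log^3n\log(nW))$ time [Li25]. So any set $S$ can be solved in $O(\Lambda\operatorname{vol}(S))$ time, where $\Lambda\ge2$ is $\log^5n$ rounded up to a power of two.

## 3 The Framework

### 3.1 Basic Subroutines

The procedure $\mathrm{Carve}(X,r,J)$ starts with $U=X$ and repeats the following $4^J$ times, or until $U$ is empty:

1. Choose a pivot $c\in U$ with probability proportional to $\operatorname{vol}(c)$.
2. Choose a direction, in or out, by a fair coin, and a radius $R\sim\mathcal D(r,J)$.
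3. Remove from $U$ the corresponding ball of radius $R$ around $c$ in $G[U]$.

This is an $(r,J)$-peeling, and we call $J$ its *budget*. The remainder is empty if $4^J\ge n$. We prove the next lemma in Section 6.

**Lemma 3.1 (Carve).** $\mathrm{Carve}(X,r,J)$ takes $O(\operatorname{vol}(X))$ expected time and has these properties.

- (a) For fixed $Z\subseteq X$, the balls with pivot in $Z$ have expected total volume at most $\operatorname{vol}(Z)$.
- (b) The remainder $U$ satisfies $\mathbb E[\operatorname{pairs}(U,7r/8)]\le4^{-J}\operatorname{vol}(X)^2$.
- (c) Suppose each ball is carved again with the same $r$ and $J$. The balls $B$ of this second round satisfy
$$\mathbb E\sum_B\operatorname{vol}(B)\operatorname{rng}(B)\le\operatorname{vol}(X)\left(\tfrac23\operatorname{rng}(X)+2r\right).$$

The second subroutine, proved in Appendix A, combines the solutions of the parts.

**Lemma 3.2 (Merge).** Consider an $(r,J)$-peeling of $X$ that is produced by Carve or has a single step with known $f_1$. Suppose $J\operatorname{rng}(X)/r=O(\log^2n)$. A deterministic procedure computes $\delta_X$ from the solutions of the parts. Its expected time, over the randomness of the peeling, is
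$$O\big(\operatorname{vol}(X)\,(1+J\operatorname{rng}(X)/r)\big).$$

### 3.2 The Interface of the Main Algorithms

A *decomposition* of $X$ peels $X$, then possibly peels some of the parts, and so on. The sets that are not peeled further are its *leaves*, and they partition $X$. Its *cost* is the time to build it plus the time to merge solutions from the leaves up to $X$. Its *gain* is
$$\sum_{\text{leaves }Y}\operatorname{vol}(Y)\log\frac{\operatorname{vol}(X)}{\operatorname{vol}(Y)}.$$

**Theorem 3.3 (Refine).** Let $\operatorname{rng}(X)\le D$ and $M=\operatorname{vol}(X)$. The call $\mathrm{Refine}(X,D/8,1)$ builds a decomposition of $X$ with
$$M+\mathbb E[\text{cost}]=O\big(\mathbb E[\text{gain}]+\operatorname{pairs}(X,D/8)/M\big).$$

**Theorem 3.4 (Solve).** In a restricted graph, $\delta_V$ can be computed

- (a) in $O(m\log n)$ expected time, and
- (b) deterministically in $O(m\log n(\log\log n)^4)$ time.

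Appendix B reduces the general problem to $O(\log(nW))$ time-limited runs of these algorithms. This yields Theorems 1.1 and 1.2.

## 4 Algorithm Refine (Theorem 3.3)

Throughout this section, $M$ is the volume of the set $X$ in the top-level call. Fix $\epsilon=1/100$, $A=2^{28}$ and $C=2^{37}$. Note that $C\epsilon\ge4A$.

A call $\mathrm{Refine}(Y,r,J)$ uses the following random process. Let $\mathcal F_0=\{Y\}$. In *stage* $j\ge0$, carve every member of $\mathcal F_j$ and then carve every resulting ball, always with radius parameter $r$ and budget $C^{j+1}J$. Let $\mathcal B_j$ be the family of second-round balls. Let $\mathcal F_{j+1}$ be the family of nonempty remainders from both rounds. Put
$$q_j=\mathbb E[\operatorname{vol}(\mathcal F_j)]/\operatorname{vol}(Y).$$
Thus $\mathbb E[\operatorname{vol}(\mathcal B_j)]=(q_j-q_{j+1})\operatorname{vol}(Y)$.

> **Algorithm 1: $\mathrm{Refine}(Y,r,J)$**
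>
> 1. Set $\hat q_0=1$ and draw $\xi$ uniformly from $[0,1]$.
> 2. For $k=0,1,2,\dots$:
>    - (a) Let $p_k=5/(4C^k\hat q_k)$. If $\xi>p_k$, return and leave $Y$ undivided.
>    - (b) Make $A^{k+1}$ independent trial runs of stages $0,\dots,k$. Let $\hat q_{k+1}$ be the average of $\operatorname{vol}(\mathcal F_{k+1})/\operatorname{vol}(Y)$ over them. Discard the runs.
>    - (c) If $\hat q_{k+1}\le\epsilon\hat q_k$, exit the loop.
> 3. Run stages $0,\dots,k$ with fresh randomness, and add their peelings to the decomposition.
> 4. If $k\ge1$, call $\mathrm{Refine}(B,7r/8,C^kJ)$ for every $B\in\mathcal B_k$.

### 4.1 Overview

Think of $J\operatorname{vol}(Y)$ as the *mass* of a call. When $Y$ is passed to a recursive call, its balls of radius $r$ typically have volume at most $2^{-J}M$. If stage 0 covers most of $Y$ by balls, the call therefore turns its mass into gain. Otherwise it finds a later stage that covers most of what is left, and recurses on the balls of that stage.

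The probability $p_k$ makes the expected mass of the children about $5/4$ times that of the parent, whichever $k\ge1$ occurs. Since $5/4>1$, the total mass is dominated by the calls that produce gain.

The merging cost of a call is its mass times $\operatorname{rng}(Y)/r$. From one generation to the next this quantity is multiplied by about $\frac54\cdot\frac23\cdot\frac87<1$, up to an additive term proportional to the mass. So the total cost is also proportional to the total mass.

### 4.2 Full Analysis

**Parameters.** Stage $k\ge1$ is run only if $\hat q_k>0$, which forces $C^kJ<\log n$. So all budgets are $O(\log n)$, and the recursion has depth at most $\log_C\log n$. Hence $\operatorname{rng}(Y)/r\le8\log n$ in every call, and Lemma 3.2 applies to every peeling.

For a call $(Y,r,J)$, define
$$\mu=J\operatorname{vol}(Y),\qquad\rho=\mu\operatorname{rng}(Y)/r,\qquad h=J\operatorname{heavy}(Y,r,2^{-J}M).$$
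Let $\mu',\rho',h'$ be the sums of these quantities over its children. If the loop exits with $k=0$, let $g$ be $J$ times the total volume of the members of $\mathcal B_0$ that have volume at most $2^{-J}M$. Otherwise let $g=0$.

**Lemma 4.1.** Conditioned on the arguments of a call:

- (a) its trial runs, peelings and merges take $O(\mu+\rho)$ expected time;
- (b) $\mathbb E[\frac45\mu'+g]\ge0.97\mu-h$;
- (c) $\mathbb E[\rho']\le0.97\rho+3\mu$;
- (d) $\mathbb E[h']\le0.01\mu$.

*Proof.* Imagine that all the estimates $\hat q_j$ are drawn in advance. Let $k$ be the first index with $\hat q_{k+1}\le\epsilon\hat q_k$. For $j\le k$ we have $\hat q_j\ge\epsilon^j$ and $\hat q_k\ge\epsilon^{k-j}\hat q_j$. In particular $p_0>\dots>p_k$, and $p_j\le\frac54(C\epsilon)^{-j}$.

Condition on the estimates. Step 3 is then reached with probability $1$ if $k=0$, and with probability $p_k<1$ if $k\ge1$. Its randomness is independent of $\xi$ and of the estimates.

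Let $\mathcal E=\sum_{j\ge1}\epsilon^{-j}|\hat q_j-q_j|$. Since $\hat q_j$ is the mean of $A^j$ independent variables in $[0,1]$, we have $\mathbb E|\hat q_j-q_j|\le A^{-j/2}$. Therefore $\mathbb E[\mathcal E]\le0.01$. Using $\hat q_j\ge\epsilon^j$ for $j\le k$, we get
$$q_j\le(1+\mathcal E)\,\epsilon^{j-k}\hat q_k\quad(j\le k),\qquad q_k-q_{k+1}\ge(1-\epsilon-2\mathcal E)\,\hat q_k.\tag{3}$$
In each part below we bound the conditional expectation and then average over the estimates.

(a) The trial runs of iteration $j$ take place with probability at most $\frac54(C\epsilon)^{-j}$. They take $O((j+1)A^{j+1}\operatorname{vol}(Y))$ expected time. As $C\epsilon\ge4A$, the sum over $j$ is $O(\operatorname{vol}(Y))$.

Subsets of $Y$ have range at most $\operatorname{rng}(Y)$. By Lemmas 3.1 and 3.2, stage $j$ of Step 3 thus has expected cost $O(C^jq_j(\mu+\rho))$. By (3),
$$p_k\sum_{j\le k}C^jq_j\le\tfrac54(1+\mathcal E)\sum_{j\le k}(C\epsilon)^{j-k}=O(1+\mathcal E).$$

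(b) If $k\ge1$, the expectation of $\frac45\mu'$ is
$$\tfrac45\,p_k\,C^kJ\,(q_k-q_{k+1})\operatorname{vol}(Y)\ge(1-\epsilon-2\mathcal E)\mu.$$
Suppose $k=0$. A member of $\mathcal B_0$ of volume more than $2^{-J}M$ lies inside a first-round ball whose pivot is counted in $\operatorname{heavy}(Y,r,2^{-J}M)$. By Lemma 3.1(a), the expectation of $g$ is at least $(1-q_1)\mu-h\ge(1-\epsilon-2\mathcal E)\mu-h$.

(c) There are no children if $k=0$. Otherwise, apply Lemma 3.1(c) to each member of $\mathcal F_k$. The expectation of $\rho'$ is at most
$$p_k\,C^kJ\,q_k\operatorname{vol}(Y)\,\frac{\frac23\operatorname{rng}(Y)+2r}{7r/8}\le\tfrac{10}7(1+\mathcal E)\left(\tfrac23\rho+2\mu\right).$$
The claim follows from $\frac{10}7\cdot1.01<1.45$.

(d) Let $k\ge1$ and $J'=C^kJ$, which is the budget of stage $k-1$. Every member $U$ of $\mathcal F_k$ is the remainder of some $\mathrm{Carve}(T,r,J')$, and these sets $T$ have total volume at most $2\operatorname{vol}(Y)$. By (1), Lemma 3.1(b) and $\operatorname{vol}(T)\le M$,
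$$\mathbb E[\operatorname{heavy}(U,7r/8,2^{-J'}M)]\le2^{1-J'}\operatorname{vol}(T).$$
The children are disjoint subsets of these remainders, and passing to a subset only shrinks balls. So the expectation of $h'$ is at most $4J'2^{-J'}\operatorname{vol}(Y)\le0.01\mu$. ∎

**Proof of Theorem 3.3.** Let $\bar\mu,\bar\rho,\bar h,\bar g$ be the expected sums over all calls. They are finite because the depth is bounded. The top-level call has $\mu_0=M$ and $\rho_0\le8M$, and by (1) it has $h_0\le4\operatorname{pairs}(X,D/8)/M$. Summing Lemma 4.1(b)–(d) over all calls gives
$$\tfrac45\bar\mu+\bar g\ge0.97\bar\mu-\bar h,\qquad\bar\rho\le\rho_0+0.97\bar\rho+3\bar\mu,\qquad\bar h\le h_0+0.01\bar\mu.$$
The first and third inequalities give $0.16\bar\mu\le\bar g+h_0$. The second gives $\bar\rho=O(\bar\mu)$, because $M\le\bar\mu$. By Lemma 4.1(a),
$$M+\mathbb E[\text{cost}]=O(\bar\mu)=O(\bar g+h_0).$$
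Finally, every set $B$ counted in the $g$ of a call is a leaf with $\log(M/\operatorname{vol}(B))\ge J$, and no leaf is counted twice. Hence $\bar g\le\mathbb E[\text{gain}]$. ∎

## 5 Algorithm Solve (Theorem 3.4(a))

The term $\operatorname{pairs}(X,D/8)/M$ in Theorem 3.3 is paid for by a second decomposition.

$\mathrm{Split}(X,D)$ picks $c\in X$ with probability proportional to volume, and draws independent radii $R,R'\sim\mathcal D(D/4,1)$. It peels $X$ by one out-step with function $d_X(c,\cdot)$ and radius $R$. It then peels each of the two parts by one in-step with function $d_X(\cdot,c)$ and radius $R'$.

The leaf $\{v:d_X(c,v)\le R,\ d_X(v,c)\le R'\}$ is the *core*. By (2), its range is at most $R+R'\le D/2$. If $\operatorname{rng}(X)\le D$, then Split has expected cost $O(\operatorname{vol}(X))$, by Lemma 3.2 and the linear-time ball growing of Section 6.

**Lemma 5.1.** With $M=\operatorname{vol}(X)$, Split satisfies
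$$\mathbb E[\text{gain}+\operatorname{vol}(\text{core})]\ge\operatorname{pairs}(X,D/8)/(3M).$$

*Proof.* Call a triple $(c;u,v)$ *good* for given radii if, with pivot $c$, either $u$ is in the core or $u$ and $v$ are in different leaves. Draw $x,y,z\in X$ independently, in proportion to volume. Since $\log(1/t)\ge1-t$, the left side of the lemma is at least $M\Pr[(x;y,z)\text{ is good}]$.

Suppose that $d_X(x,y)\le D/8$, and that neither $(x;y,z)$ nor $(y;x,z)$ is good for the radii $(R,R')$. Both radii exceed $D/8$.

- With pivot $x$, the vertex $y$ is in the out-ball but not in the core. So $y$, and with it $z$, is outside the in-ball. That is, $d_X(z,x)>R'$.
- With pivot $y$, the vertex $x$ is in the in-ball, so $z$ is too. That is, $d_X(z,y)\le R'$.

Hence $(z;x,y)$ is good for the radii $(R',R)$. The three triples are good with the same probability, so three times that probability is at least $\Pr[d_X(x,y)\le D/8]=\operatorname{pairs}(X,D/8)/M^2$. ∎

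> **Algorithm 2: $\mathrm{Solve}(X,D)$**, where $\operatorname{rng}(X)\le D$
>
> 1. If $|X|=1$ or $D<1$, return the zero function.
> 2. By a fair coin, decompose $X$ with either $\mathrm{Refine}(X,D/8,1)$ or $\mathrm{Split}(X,D)$.
> 3. Call $\mathrm{Solve}(Y,D/2)$ on the core, if there is one, and $\mathrm{Solve}(Y,D)$ on every other leaf $Y$.
> 4. Merge the solutions up to $X$.

We start with $X=V$ and with $D$ equal to $2n$ rounded up to a power of two. The condition $\operatorname{rng}(X)\le D$ is preserved, so the output is correct by Lemmas 2.3 and 3.2.

**Running time.** Define
$$\Phi(X,D)=\operatorname{vol}(X)\log(2D\operatorname{vol}(X))\ge0.$$
The *drop* of a call is its $\Phi$ minus the total $\Phi$ of its children. It equals the gain, plus the volume of the core if there is one. By Theorem 3.3 and Lemma 5.1, the expected time of a call that passes Step 1, excluding its recursive calls to Solve, is at most a constant times its expected drop.

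The drops in any number of recursion levels sum to at most the initial value of $\Phi$, which is $O(m\log n)$. By monotone convergence, the total expected time is $O(m\log n)$. ∎

## 6 Analysis of Carve (Lemma 3.1)

### 6.1 Running Time

Make $\operatorname{vol}(v)$ tokens for each $v\in X$ and shuffle them. The owner of the next token that still belongs to $U$ is a pivot with the right distribution.

To grow a ball, run Dijkstra's algorithm with one FIFO queue of scanned edges for each distinct length, as in [OMSW10]. Each queue is sorted by tentative distance. There are $O(\log n)$ lengths, so (T1) maintains the queue heads in constant time per operation. Growing a ball $B$ and clearing the queues thus takes $O(\operatorname{vol}(B))$ time. The balls are disjoint, so the total is $O(\operatorname{vol}(X))$.

### 6.2 A Symmetry Between In-Balls and Out-Balls

Let $O$ and $I$ be the unions of the out-balls and of the in-balls. For $v\in O\cup I$, let $c(v)$ be the pivot of the ball containing $v$. The following is a mass-transport identity.

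**Claim 6.1.** For every fixed $F:X\to\mathbb R$,
$$\mathbb E\sum_{v\in O}\operatorname{vol}(v)F(c(v))=\mathbb E\sum_{v\in I}\operatorname{vol}(v)F(v).$$
The same holds with $O$ and $I$ exchanged.

*Proof.* Condition on the set $U$ at the start of a step. The expected contribution of this step to either side is
$$\sum_{a,b\in U}\frac{\operatorname{vol}(a)\operatorname{vol}(b)}{2\operatorname{vol}(U)}\,\Pr[R\ge d_U(a,b)]\,F(a).$$
On the left, $a$ is the pivot and its out-ball captures $b$. On the right, $b$ is the pivot and its in-ball captures $a$. The exchanged statement is symmetric. ∎

**Proof of Lemma 3.1(a).** Take $F$ to be the indicator of $Z$, and add the two identities. ∎

**Proof of Lemma 3.1(b).** Since $R\ge7r/8$, step $i$ removes expected volume at least $\operatorname{pairs}(U_i,7r/8)/\operatorname{vol}(X)$, given $U_i$. This is at least the same expression for the final remainder. If Carve stops early, the remaining steps contribute zero to both sides. The $4^J$ steps remove volume at most $\operatorname{vol}(X)$ in total, which gives the bound. ∎

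### 6.3 The Average Range Shrinks

**Proof of Lemma 3.1(c).** For a set $Y$, put
$$\mathcal R(Y)=\operatorname{vol}(Y)\operatorname{rng}(Y),$$
$$\mathcal Q(Y)=\min\Big\{\sum_{v\in Y}\operatorname{vol}(v)\big(\pi(v)-\min_Y\pi\big),\ \sum_{v\in Y}\operatorname{vol}(v)\big(\max_Y\pi-\pi(v)\big)\Big\}.$$
Let $\mathcal R_1$ and $\mathcal Q_1$ be the expected sums of $\mathcal R$ and $\mathcal Q$ over the first-round balls. Let $\mathcal R_2$ be the expected sum of $\mathcal R$ over the second-round balls. Write $a(v)=\pi(v)-\min_X\pi$ and $b(v)=\max_X\pi-\pi(v)$, so that $a(v)+b(v)=\operatorname{rng}(X)$.

By (2), an out-ball with pivot $c$ has range at most $a(c)+r$, and an in-ball has range at most $b(c)+r$. Claim 6.1 gives
$$\mathcal R_1\le\mathbb E\Big[\sum_{v\in I}\operatorname{vol}(v)a(v)+\sum_{v\in O}\operatorname{vol}(v)b(v)\Big]+r\operatorname{vol}(X).\tag{4}$$
Bounding $\mathcal Q$ by its first term on out-balls and by its second term on in-balls gives
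$$\mathcal Q_1\le\mathbb E\Big[\sum_{v\in O}\operatorname{vol}(v)a(v)+\sum_{v\in I}\operatorname{vol}(v)b(v)\Big].$$
Adding the two inequalities,
$$\mathcal R_1+\mathcal Q_1\le\mathcal R(X)+r\operatorname{vol}(X).\tag{5}$$

Claim 6.1 with $F\equiv1$ shows that $\mathbb E\operatorname{vol}(I)=\mathbb E\operatorname{vol}(O)\le\operatorname{vol}(X)/2$. So each of the two sums in (4) has expectation at most $\mathcal R(X)/2$. One of them is also at most $\mathcal Q(X)$. Thus
$$\mathcal R_1\le\tfrac12\mathcal R(X)+\mathcal Q(X)+r\operatorname{vol}(X).$$
Applying this last inequality to the carving of each first-round ball gives $\mathcal R_2\le\frac12\mathcal R_1+\mathcal Q_1+r\operatorname{vol}(X)$. Clearly also $\mathcal R_2\le\mathcal R_1$. Together with (5),
$$\tfrac32\mathcal R_2\le\mathcal R_1+\mathcal Q_1+r\operatorname{vol}(X)\le\mathcal R(X)+2r\operatorname{vol}(X).\qquad∎$$

## 7 The Deterministic Algorithm (Theorem 3.4(b))

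We keep Algorithm 2 and the potential $\Phi$, and replace Steps 2 and 4. Let $L=\lceil\log\log\operatorname{vol}(V)\rceil+1$ and $H=\log\Lambda=O(L)$. It suffices to find, for every call, a decomposition whose cost is $O(L^4)$ times its drop.

### 7.1 Merging with Nested Shells

Given a peeling and a *width* $\tau$, define
$$y_i(v)=\operatorname{vol}(v)\big(1+|\{i'<i:v\in S_{i'}(\tau)\}|\big).$$
The *overlap* of the peeling is
$$\operatorname{ov}=\sum_i\sum_{j=0}^H2^j\,y_i\big(S_i(2^{-j}\tau)\big).$$

**Lemma 7.1.** Let $\operatorname{rng}(X)\le D$ and $\tau\le D$. Given a peeling of $X$, its shells, and the solutions of its parts, we can solve $X$ in $O(L(D/\tau)(\operatorname{vol}(X)+\operatorname{ov}))$ time.

*Proof.* Call the sets $S_i(2^{-j}\tau)$ the *level-$j$ shells*, and let $n_j(v)$ be the number of them that contain $v$. Solve the level-$H$ shells by (T3), in $O(\operatorname{ov})$ total time.

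Once the level-$j$ shells are solved, we can solve any $Y\subseteq X$ as follows. Take the list of Lemma A.2 for thickness $2^{-j}\tau$, and intersect its members with $Y$. By Lemma 2.3, each shortest path has a labeling with at most $2^{j+1}D/\tau$ descents. Lemma A.1 therefore solves $Y$ in time
$$O\Big(L\,2^j\,\frac D\tau\sum_{v\in Y}\operatorname{vol}(v)(1+n_j(v))\Big).$$

For $j=H,\dots,1$, apply this to every level-$(j-1)$ shell. We have $n_j\le n_{j-1}$. If $S_i(2^{1-j}\tau)$ is the $t$-th level-$(j-1)$ shell to contain $v$, then $y_i(v)\ge t\operatorname{vol}(v)$. Hence
$$\sum_v\operatorname{vol}(v)\,n_{j-1}(v)(1+n_j(v))\le2\sum_iy_i\big(S_i(2^{1-j}\tau)\big).$$
All the shells together thus take $O(L(D/\tau)\operatorname{ov})$ time. A final application with $j=0$ and $Y=X$ completes the proof. ∎

**Lemma 7.2.** Let $T=\{v:a<f(v)\le a+4\tau\}$, and let $y$ be nonnegative vertex weights. In $O(L^2(1+|T|))$ time we can find $R\in[a+\tau,a+3\tau]$ with
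$$\sum_{j=0}^H2^j\,y\big(\{v:R-2^{-j}\tau<f(v)\le R+2^{-j}\tau\}\big)\le(H+1)\,y(T).$$

*Proof.* All these sets lie in $T$. For uniform $R$, a vertex is in the $j$-th set with probability at most $2^{-j}$, so a suitable $R$ exists. The left side is a step function of $R$ with $O(L|T|)$ breakpoints. Sort them by (T2) and sweep. ∎

### 7.2 The Decomposition

We use Seymour's size-dependent region growing [Sey95], with interleaved in- and out-searches as in [Li25]. Let $M=\operatorname{vol}(X)$. For $0\le k\le L$, set
$$x_k=2^{-2^k}M,\qquad a_k=\Big(1-\frac kL\Big)\frac D8,\qquad\tau_k=\frac D{2^{k+7}L}.$$
Note that $x_0=M/2$ and $x_L<1$.

Every ball we create has a *class* in $\{1,\dots,L\}$. Let $U^k$ be $X$ minus the balls of class at most $k$ created so far, so $X=U^0\supseteq\dots\supseteq U^L$. Each class keeps weights $y^k$, initially equal to $\operatorname{vol}$. We maintain $y^k(U^k)\le M$.

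**A search.** A search from $c\in U^L$ in a given direction tries the classes $k=L,L-1,\dots,1$ in turn. For class $k$, it grows a ball around $c$ in $G[U^k]$ through the radii $a=a_k,\ a_k+4\tau_k,\ a_k+8\tau_k,\dots$.

- It *succeeds* at the first $a$ for which the annulus $T$ between radii $a$ and $a+4\tau_k$ has at most half the $y^k$-weight of the ball of radius $a$.
- It abandons class $k$ as soon as the volume it has reached exceeds $x_{k-1}$.

The search *fails* if it abandons class 1.

We claim that whenever class $k$ is tried, the ball of radius $a_k$ in $G[U^k]$ has volume more than $x_k$. This is clear for $k=L$. Suppose it holds for $k$. There are $2^{k+2}$ annuli between $a_k$ and $a_{k-1}$, and $(3/2)^{2^{k+2}}x_k>M\ge y^k(U^k)$. So one of these annuli passes the test. If class $k$ is abandoned nevertheless, then the ball of radius $a_{k-1}$ has volume more than $x_{k-1}$ in $G[U^k]$, and hence in $G[U^{k-1}]$. This proves the claim. It also shows that after a failed search, the ball of radius $D/8$ in $G[X]$ has volume more than $M/2$.

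**The main loop.** While $U^L\ne\emptyset$, pick any $c\in U^L$ and interleave its out-search and in-search. If both fail, stop. Otherwise take the first one to succeed, say in class $k$, and do the following.

1. Choose $R$ by Lemma 7.2, with weights $y^k$ and width $\tau_k$.
2. Create the class-$k$ ball $B$ of radius $R$. Its volume is at most $x_{k-1}$.
3. Add $\operatorname{vol}(v)$ to $y^k(v)$ for each $v$ in its $\tau_k$-shell.

Measured before the update, $y^k(T)\le y^k(B)/2$, so $y^k(U^k)$ decreases by at least $y^k(B)/2$. This preserves the invariant. It also shows that the values $y^k(B)$ in class $k$ sum to at most $2M$. So the steps of class $k$ have overlap at most $(H+1)M$.

The abandoned classes of the successful search take $O(L+x_k)$ time, and $x_k<y^k(B)$. The whole iteration therefore takes $O(L^2y^k(B))$ time, and the loop takes $O(L^3M)$ time. It ends in one of two ways.

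**Case 1: both searches from some $c$ fail.** Discard all the balls and perform Split with pivot $c$. Choose its two radii by Lemma 7.2, with $a=D/8$, $\tau=D/32$ and $y=\operatorname{vol}$. They lie in $[D/8,D/4]$, so the core has range at most $D/2$. Every other leaf misses a ball of volume more than $M/2$. The drop is thus at least $M$. By Lemma 7.1, the cost is $O(L^3M)$.

**Case 2: $U^L$ becomes empty.** Let $V_k$ be the final value of $U^k$. Choose $k^*\ge1$ with $\operatorname{vol}(V_{k^*-1}\setminus V_{k^*})\ge M/L$.

The steps of class $k$, restricted to $V_{k-1}$, form a peeling of $V_{k-1}$ with remainder $V_k$. Restriction only shrinks balls and shells, so the overlap is still $O(LM)$. Our decomposition consists of these peelings for $k=1,\dots,k^*$. The balls of class $k^*$ give a drop of at least $2^{k^*-1}M/L$. By Lemma 7.1, the cost is
$$O(L^3M)+\sum_{k\le k^*}O(L\cdot2^kL\cdot LM)=O(2^{k^*}L^3M).$$

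In both cases the cost is $O(L^4)$ times the drop. The drops sum to $O(m\log n)$, which proves Theorem 3.4(b). ∎

## Appendix A: Proof of Lemma 3.2 (Merge)

Let $F_1,\dots,F_p$ be a list of sets. A *labeling* of a path gives each vertex the index of a set that contains it. A *descent* is an edge along which the index decreases.

The first bound in the next lemma is a variant of the ordered merge of [Duo26]. It uses the Bellman-Ford/Dijkstra hybrid of [DI17, BNW22].

**Lemma A.1.** Let $F_1\cup\dots\cup F_p=Y$ with $p=O(n)$. Suppose each vertex comes with the sorted list of the sets containing it, and each $F_j$ comes with a feasible integer price function $\phi_j$ with values in $(-n,0]$. Suppose also that each $v\in Y$ is the end of a path in $G[Y]$ of weight $\delta_Y(v)$ that has a labeling with at most $\beta(v)$ descents. Put
$$K=\sum_j\sum_{v\in F_j}\operatorname{vol}(v)(1+\beta(v)).$$
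Then $Y$ can be solved in $O(K\log\log n)$ time. If $\phi_j=\delta_{F_j}$ for all $j$, the sets are nonempty, and $\max_v\beta(v)=O(\log^7n)$, the time is $O(K)$. The algorithm need not know $\beta$.

*Proof.* **The auxiliary graph.** Make a copy $(v,j)$ for each $v\in F_j$. Join the copies of $v$ in a cycle of zero-weight arcs, in increasing order of $j$. For each edge $(u,v)$ of $G[Y]$ and each copy $(u,j)$, add an arc of weight $w(u,v)$. It leads to the first copy of $v$ with index at least $j$, or to the first copy of $v$ if there is none. Merging the sorted lists builds this graph in $O(K)$ time.

Call an arc *backward* if it decreases the index, and *forward* otherwise. An edge $(u,v)$ labeled $(j,j')$ can be simulated by its arc followed by zero-weight arcs. This uses no backward arc if $j\le j'$, and one otherwise. Conversely, every auxiliary walk projects to a walk of equal weight. So the minimum weight of a walk ending at any copy of $v$ is $\delta_Y(v)$, and it is attained with at most $\beta(v)+1$ backward arcs.

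Let $N_j=n$ in the general case and $N_j=|F_j|$ in the special case. Define
$$\phi(v,j)=\phi_j(v)-\sum_{j'<j}N_{j'}.$$
We have $-N_j<\phi_j\le0$, and all weights are at least $-1$. So every forward arc has nonnegative reduced weight.

**The rounds.** Start with all distance estimates $d(x)=0$ and all copies active. Each round has two phases.

1. Run Dijkstra's algorithm on the forward arcs, with keys $d(x)-\phi(x)$. The queue starts with the active copies, and any other copy enters it only when its estimate drops.
2. Relax the backward arcs leaving the copies extracted in phase 1. The heads whose estimates drop are the active copies of the next round.

Stop when no copy is active. Within a round, the extracted keys never decrease, so each copy is extracted at most once. Every estimate is the weight of a walk. By induction on $t$, after phase 1 of round $t+1$ the estimate $d(x)$ is at most the weight of every walk that ends at $x$ and has at most $t$ backward arcs. A copy of $v$ is therefore extracted at most $\beta(v)+2$ times. There are $O(K)$ operations in total, and (T2) gives the first bound.

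**The special case.** Let $N=\sum_j|F_j|$. All keys lie in $[-N,N]$, so we keep one bucket per key, as in [Dia69]. Group the buckets into blocks of $\lceil\log^7n\rceil$ consecutive keys, and store the nonempty buckets of each block by (T1). A queue operation takes constant time, apart from one scan over the blocks in each round. There are $O(\log^7n)$ rounds, so these scans take $O(K)$ time. ∎

Given a peeling with $t$ steps and a thickness $\tau>0$, define lists by $\mathcal L_{t+1}=(U_{t+1})$ and
$$\mathcal L_i=\begin{cases}(\mathcal L_{i+1},\,S_i(\tau),\,B_i)&\text{for an out-step},\\(B_i,\,S_i(\tau),\,\mathcal L_{i+1})&\text{for an in-step},\end{cases}$$
omitting empty sets. The next lemma is a two-sided version of the padding argument in [Li25, Duo26].

**Lemma A.2.** Every path $P$ in $G[X]$ has a labeling by $\mathcal L_1$ with at most $\ell(P)/\tau$ descents.

*Proof.* We first show, by downward induction on $i$, that a path in $G[U_i]$ of length at most $\tau$ has a labeling by $\mathcal L_i$ with no descent. Let $i$ be an out-step; for an in-step, read the path backward.

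The portion before the first vertex of $B_i$ lies in $U_{i+1}$ and is labeled by induction. All later vertices have $f_i\le R_i+\tau$. They lie in $S_i(\tau)$ until the first vertex with $f_i\le R_i-\tau$. From that vertex on they have $f_i\le R_i$, so they lie in $B_i$.

Now split $P$ greedily into maximal subpaths of length at most $\tau$, joined by single edges. Each subpath together with the joining edge after it has length more than $\tau$. Only the joining edges can be descents. ∎

**Proof of Lemma 3.2.** Let $\sigma=r/(16J)$ and $\tau=\sigma/\Lambda$. Find the shells $S_i(\tau)$ by growing each ball to radius $R_i+\tau$, and solve them by (T3). Then apply Lemma A.1 to $\mathcal L_1$.

The density of $\mathcal D(r,J)$ is non-increasing on its support. At a point $x$ of the support it is at most $(\Pr[R\ge x]+2\cdot4^{-J})/\sigma$, and it never exceeds $1/\sigma$. Hence, for all $x$ and all $z\ge0$,
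$$\Pr[x\le R<x+z]\le\frac z\sigma\big(\Pr[R\ge x]+2\cdot4^{-J}\big).\tag{6}$$

*Cut edges.* Label every vertex by the part containing it, and call an edge *cut* if it is then a descent. An out-step $i$ cuts an edge $(u,v)$ of $G[U_i]$ only if $f_i(u)\le R_i<f_i(u)+\ell(u,v)$. By (6), the conditional probability of this is at most $\ell(u,v)/\sigma$ times the sum of $2\cdot4^{-J}$ and the probability that the step removes $u$. In-steps are symmetric. An edge leaves $G[U_i]$ at most once, and there are at most $4^J$ steps. So an edge $e$ is cut with probability at most $3\ell(e)/\sigma$.

*Shells.* Fix a step $i$ and a vertex $v\in U_i$. Let $p=\Pr[R_i\ge f_i(v)]$ and $p'=\Pr[R_i\ge f_i(v)-\tau]$. Since $\tau\le\sigma/2$, (6) gives $p'\le2p+2\cdot4^{-J}$. By (6) again, $v\in S_i(\tau)$ with probability at most $(2\tau/\sigma)(2p+4\cdot4^{-J})$. Summing over the steps and the vertices,
$$\mathbb E\sum_i\operatorname{vol}(S_i(\tau))\le12\,\frac\tau\sigma\operatorname{vol}(X).$$
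So finding and solving the shells takes $O(\operatorname{vol}(X))$ expected time.

*Total.* Before the peeling is drawn, fix for each $v$ a path $P_v$ in $G[X]$ of weight $\delta_X(v)$ that ends at $v$. By Lemma 2.3, $\ell(P_v)\le2\operatorname{rng}(X)$. Let $\operatorname{cut}(P_v)$ be the number of its cut edges. By Lemma A.2, we may take
$$\beta(v)=\min\{\operatorname{cut}(P_v),\,2\operatorname{rng}(X)/\tau\}=O(\log^7n).$$
Using the first term for the parts and the second for the shells,
$$K\le\sum_v\operatorname{vol}(v)\big(1+\operatorname{cut}(P_v)\big)+\Big(1+\frac{2\operatorname{rng}(X)}\tau\Big)\sum_i\operatorname{vol}(S_i(\tau)).$$
The expectation of the right side is $O(\operatorname{vol}(X)(1+\operatorname{rng}(X)/\sigma))$. ∎

## Appendix B: Proof of Theorems 1.1 and 1.2

A reduction with the same overhead is due to [BCF23], and the way we extract a cycle is from [BNW22]. We include a short proof for completeness.

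Multiply all input weights by $3n^2$. Let $\lambda^*$ be the least nonnegative real such that $w+\lambda^*$ has no negative cycle. Then $\lambda^*=0$ if the input has no negative cycle, and $\lambda^*\ge3n$ otherwise.

We maintain a price function $\phi$ and an integer $\lambda\ge0$ with $w_\phi+\lambda\ge0$ on every edge. The *gap* $\Gamma=\lambda-\lambda^*$ is therefore nonnegative. We also maintain a step size $\Delta$. Initially $\phi=0$, $\lambda=3n^2W$ and $\Delta=1$. Let $\kappa=\lceil\log(3n^2W)\rceil$.

**One step.** Form the weights
$$w'=\min\{2n,\ \lfloor(w_\phi+\lambda)/\Delta\rfloor-1\}.$$
Run the algorithm of Theorem 3.4 on $w'$. Abort it on an illegal operation, or after four times its time bound for restricted graphs. The step *succeeds* if $\Delta\le\lambda$ and the output is a feasible price function $\psi$ for $w'$ with values in $(-n,0]$.

- On success, set $\phi\leftarrow\phi+\Delta\psi$ and $\lambda\leftarrow\lambda-\Delta$, and double $\Delta$. This preserves the invariant.
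- On failure, halve $\Delta$ unless it equals 1.

Call a step *safe* if $3\Delta\le\Gamma$. In a safe step $w'$ is restricted. Indeed, a cycle with an edge of weight $2n$ has weight more than $n$, and any other cycle has mean at least $\Gamma/\Delta-2\ge1$. So a safe step fails with probability at most $1/4$, and it never fails with the deterministic algorithm.

**Claim B.1.** Let $c>72$. After $T=c\kappa$ steps we have $\Gamma<3$, except with probability $e^{-T/72}$. With the deterministic algorithm there is no exception.

*Proof.* Suppose $\Gamma\ge3$ throughout. A success requires $\Delta\le\Gamma\le2^\kappa$, so successes outnumber failures by at most $\kappa+1$.

Let $z=\max\{0,\lceil\log(3\Delta/\Gamma)\rceil\}$, which is initially 0. An unsafe failure decreases $z$ by 1. A safe failure, or a success with $\Delta\le\Gamma/7$, leaves $z=0$. Every other success multiplies $\Gamma$ by some $\theta\le6/7$ and raises $z$ by at most $2+\log(1/\theta)$. There are at most $5\kappa$ such successes, and they raise $z$ by at most $11\kappa$ in total. So there are at most $11\kappa$ unsafe failures.

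If $F$ is the number of safe failures, it follows that $T\le2F+23\kappa+1$, and hence $F>T/3$. By the Azuma–Hoeffding inequality, this has probability at most $e^{-T/72}$. ∎

**The output.** Run $T$ steps, for a large enough constant $c$.

If $\lambda\le2$, there is no negative cycle. Run Dijkstra's algorithm from $s$ with the weights $w_\phi+\lambda$. Path weights under $w$ are multiples of $3n^2$, and adding $\lambda$ to each edge changes them by less than that. So the resulting tree is a shortest path tree of the input.

If $\lambda\ge3$, look for a cycle among the edges with $w_\phi+\lambda<3n$. Return it if its weight is negative. If we do not obtain a negative cycle, start over.

Suppose $\Gamma<3$ and $\lambda\ge3$. Then $\lambda^*>0$, so $\lambda\ge\lambda^*\ge3n$. A minimum mean cycle $Z$ has total weight $\Gamma|Z|<3n$ under the nonnegative weights $w_\phi+\lambda$, so all its edges are among those searched. Every cycle on the searched edges has mean $w$-weight less than $3n-\lambda\le0$. Hence there is no restart when $\Gamma<3$.

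The output is always correct, and each attempt makes $O(\log(nW))$ time-limited runs of Theorem 3.4. The first attempt succeeds with high probability in the randomized case, and always in the deterministic case. This proves Theorems 1.1 and 1.2. ∎
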